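\documentclass[a4paper,11pt,twoside]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Db}{{\rm D}^{\rm b}}
\newcommand{\NS}{{\rm NS}}
\newcommand{\ch}{{\rm ch}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\fib}{\operatorname{fib}}
\newcommand{\ka}{{\mathcal A}}
\newcommand{\kb}{{\mathcal B}}
\newcommand{\kc}{{\mathcal C}}
\newcommand{\kf}{{\mathcal F}}
\newcommand{\kh}{{\mathcal H}}
\newcommand{\ko}{{\mathcal O}}
\newcommand{\kp}{{\mathcal P}}
\newcommand{\kq}{{\mathcal Q}}
\newcommand{\kt}{{\mathcal T}}
\newcommand{\ku}{{\mathcal U}}
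\newcommand{\kw}{{\mathcal W}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\half}{\tfrac12}
\newcommand{\thalf}{\tfrac32}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Ulrich sheaves on surfaces not of general type]{The Fourier-Mukai transform and Ulrich sheaves on surfaces not of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every integral complex projective surface which is not of general type carries an Ulrich sheaf, for every embedding. On a smooth surface this sheaf is a vector bundle. The main step is a version of Faltings' orthogonality theorem for Bridgeland stability, valid at every rational volume on every elliptic surface with a section. We obtain it on relatively minimal surfaces by a Fourier-Mukai transform, and we show that it is preserved by blow-ups.
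\end{abstract}

\maketitle

\section{Introduction}

Let $X\subset\PP^N$ be an integral projective surface. A nonzero coherent sheaf $U$ on $X$ is an \emph{Ulrich sheaf} if $U(-1)$ and $U(-2)$ have no cohomology. Equivalently, its direct image under a finite linear projection to $\PP^2$ is a trivial bundle. In this paper, we show that \emph{$X$ carries an Ulrich sheaf whenever a resolution of $X$ has Kodaira dimension at most one} (Theorem \ref{thm:ulrich}). There is no condition on the embedding or on the singularities, and $X$ need not be minimal. If $X$ is smooth, we get an Ulrich bundle.

The main tool is an orthogonality theorem in the derived category. Faltings \cite{Fal} proved that for every semistable bundle $T$ on a curve there is a bundle $E\neq0$ such that $T\otimes E$ has no cohomology. We prove a statement of this kind for Bridgeland semistable objects on any elliptic surface with a section (Corollary \ref{cor:elliptic}). It applies to our problem because $\ko(H)$ and $\ko[1]$ are stable of the same phase for a suitable stability condition. The volume of this stability condition is imposed by $H$, so it is essential that the theorem holds at small volume as well.

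Eisenbud and Schreyer \cite{ES} asked whether every projective variety has an Ulrich sheaf, and answered the question for curves. Complete intersections were treated in \cite{HUB}. For smooth surfaces, existence is known for all embeddings of minimal surfaces of Kodaira dimension zero, by work of Beauville, Casnati and Faenzi \cite{Be1,Be2,Ca,Fae}. It is also known for nonspecial embeddings of surfaces with $p_g=q=0$ \cite{Ca}, for certain polarizations on geometrically ruled surfaces \cite{ACM} and on Weierstrass fibrations \cite{MP}, and for high multiples of a given polarization \cite{CH}. To our knowledge, the question was open for arbitrary embeddings of smooth rational surfaces, of non-minimal surfaces of Kodaira dimension zero, and of surfaces of Kodaira dimension one. The results just quoted give bundles of rank two. Our method gives no useful bound on the rank, and it says nothing about surfaces of general type.

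Our starting point is the paper of Bernardara and Hein \cite{BH}. Building on the $P$-stability of Hein and Ploog \cite{HP}, they express slope stability for a fiberlike polarization as orthogonality to a bundle on a fiber, and they carry this condition through the Fourier-Mukai transform. We use instead bundles on high degree curves in the dual fibration, as in the spectral construction \cite{FMW}. To compare the two sides, we let the polarization tend to the fiber direction while keeping its volume fixed. This limit was used by Liu, Lo and Martinez \cite{LLM} to relate Bridgeland stability and slope stability under the transform; see also \cite{Yo}. In this way the problem on a relatively minimal surface is reduced to a restriction theorem and to Faltings' theorem on a curve.

A non-minimal surface has no relative Fourier-Mukai equivalence. Such surfaces cannot be avoided, since we pass to elliptic covers of $X$. We prove that the orthogonality theorem passes from any smooth surface to its blow-up. The new orthogonal object is a general elementary modification of a direct sum of old ones. Its cohomology is computed by linear algebra, in the spirit of Crawley-Boevey's work on general representations of quivers \cite{CB}.

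Here is the plan of the paper. In Section \ref{sect:stab}, we formulate the orthogonality property and draw some consequences of the Bogomolov inequality. In Section \ref{sect:FM}, we prove the property for relatively minimal elliptic surfaces with a section and, at suitable volumes, for abelian surfaces. Section \ref{sect:blowup} deals with blow-ups, and Section \ref{sect:ulrich} with Ulrich sheaves. The Appendix contains two lemmas of linear algebra.

The ground field is $\CC$. All functors are derived, $H^j$ denotes hypercohomology, and $\fib(u)$ stands for the cone of a morphism $u$, shifted by $[-1]$.

\section{Stability and orthogonality on surfaces}\label{sect:stab}

Let $S$ be a smooth projective surface. In this section, we attach to each object $T$ of $\Db(S)$ nonnegative numbers $\rho^j(T)$, which are read off from its Harder-Narasimhan filtration. The orthogonality property says that, up to a common factor, they are the dimensions of the cohomology groups of a tensor product.

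\subsection{Bridgeland stability}
A \emph{datum} on $S$ is a pair $(B,V)$ with $B\in\NS(S)_\QQ$ and $V\in\QQ_{>0}$. We write $\ch^B=e^{-B}\ch$ and set
\[ D(T)=\ch_2^B(T)-\frac V2\rk T .\]
The values of $D$ form a discrete subgroup of $\QQ$. A real ample class $\omega$ is \emph{admissible} if $\omega^2=V$. For any real class $\alpha$, put $\deg_\alpha=\alpha\cdot\ch_1^B$.

Let $\omega$ be admissible. Let $\kt_\omega$ consist of the sheaves all of whose nonzero torsion free quotients have $\deg_\omega>0$, and $\kf_\omega$ of the torsion free sheaves all of whose subsheaves have $\deg_\omega\leq0$. The heart $\ka_\omega=\langle\kf_\omega[1],\kt_\omega\rangle$ and the central charge $-D+i\deg_\omega$ define a Bridgeland stability condition with the support property, which depends continuously on $B$ and $\omega$. See \cite{Br2,AB} and \cite[Theorem 6.10]{MS}. We denote its slicing by $\kp_\omega$, so that $\ka_\omega=\kp_\omega((0,1])$. On nonzero semistable objects, $D$ is positive for phases in $(\half,\thalf)$, zero for phase $\half$, and negative for phases in $(-\half,\half)$.

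The next lemma is a known feature of deformations which fix one component of the central charge; compare \cite{Bay}.

\begin{lemma}\label{lem:indep}
The categories $\kp_\omega(>\half)$, $\kp_\omega(\leq\half)$ and $\kp_\omega(\half)$ do not depend on the admissible class $\omega$.
\end{lemma}

\begin{proof}
The set of admissible classes is connected. It is then enough to compare two of these slicings, $\kp$ and $\kq$, at distance less than $\half$. Take $T$ in $\kp(>\half)$ and the triangle $T'\to T\to T''$ with $T'\in\kq(>\half)$ and $T''\in\kq(\leq\half)$. Since $T\in\kq(>0)$, we have $T''\in\kq((0,\half])$. Thus $D(T'')\leq0$ and $T''\in\kp(<1)$. On the other hand, $T''$ is an extension of $T'[1]$ by $T$, so it lies in $\kp(>\half)$. If it were nonzero, we would get $D(T'')>0$. Hence $\kp(>\half)\subset\kq(>\half)$, and equality follows by symmetry.

Now $\kp(\leq\half)$ is the right orthogonal of $\kp(>\half)$, and $\kp(\half)[1]$ consists of the objects of $\kp((\half,\thalf])$ with $D=0$.
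\end{proof}

We drop $\omega$ from the notation for these categories. The abelian category $\kb=\kp((\half,\thalf])$ is the heart of a bounded t-structure, and $D\geq0$ on $\kb$. We define
\[ \rho^j(T)=D\bigl(\kh^j_\kb(T)\bigr)\geq0 .\]
Then $D=\sum(-1)^j\rho^j$, and $\rho^j(T)\leq\rho^j(T')+\rho^j(T'')$ for each triangle $T'\to T\to T''$. A sheaf has $\rho^j=0$ unless $j\in\{0,1,2\}$. An object $U$ of $\ka_\omega$ has $\rho^j=0$ unless $j\in\{0,1\}$. More precisely, $U_+=\kh^0_\kb(U)$ is a subobject of $U$ in $\ka_\omega$, and
\begin{equation}\label{eq:plus}
\rho^0(U)=D(U_+),\qquad \rho^1(U)=-D(U/U_+).
\end{equation}

\begin{lemma}\label{lem:compare}
Let $\Lambda:\Db(Y)\to\Db(S)$ be an exact functor and $\kc$ the heart of a bounded t-structure on $\Db(Y)$. Suppose that $\rho^j(\Lambda U)=0$ for all $U\in\kc$ and $j\neq0,1$. Let $W\in\Db(Y)$ have cohomology objects $W^j\in\kc$. Then
\[ \rho^j(\Lambda W)=\rho^0(\Lambda W^j)+\rho^1(\Lambda W^{j-1})\geq D(\Lambda K)-D(\Lambda Q) \]
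for every subobject $K$ of $W^j$ and every quotient $Q$ of $W^{j-1}$.
\end{lemma}

\begin{proof}
The objects of $\kb$ with $D=0$ form a Serre subcategory. Modulo this subcategory, the spectral sequence $\kh^i_\kb(\Lambda W^j)\Rightarrow\kh^{i+j}_\kb(\Lambda W)$ has two adjacent columns, so it degenerates. This gives the equality. Since $\rho^{-1}$ and $\rho^2$ vanish on $\Lambda\kc$, we have $\rho^0(\Lambda W^j)\geq\rho^0(\Lambda K)\geq D(\Lambda K)$ and $\rho^1(\Lambda W^{j-1})\geq\rho^1(\Lambda Q)\geq-D(\Lambda Q)$.
\end{proof}

\subsection{The orthogonality property}

\begin{definition}
A \emph{test object} is an object $E\in\Db(S)$ of rank $r>0$ such that $\chi(T\otimes E)=rD(T)$ for all $T$. We say that $E$ \emph{computes} $T$ if
\[ H^i\bigl(\kh^j_\kb(T)\otimes E\bigr)=0\quad\text{for all $j$ and all }i\neq0 .\]
The datum $(B,V)$ is a \emph{Faltings datum} if every object of $\Db(S)$ is computed by some test object.
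\end{definition}

If $E$ computes $T$, then
\begin{equation}\label{eq:computes}
h^j(T\otimes E)=r\rho^j(T)\quad\text{for all }j .
\end{equation}
In particular, $T\otimes E$ has no cohomology if $T\in\kp(\half)$.

\begin{remark}\label{rem:easy}
The following facts are immediate.
\begin{enumerate}
\item A test object computes a direct sum if and only if it computes each summand. So it suffices to check the Faltings property on objects of $\kb$. When it holds, any finite set of objects is computed by a single test object.
\item A skyscraper sheaf $k(x)$ lies in $\kb$. A test object which computes $k(x)$ is a vector bundle in a neighborhood of $x$.
\item For a line bundle $L$, the datum $(B,V)$ is Faltings if and only if $(B+c_1(L),V)$ is.
\end{enumerate}
\end{remark}

\subsection{Consequences of the Bogomolov inequality}
Let $F$ be a torsion free sheaf in $\kt_\omega$ or in $\kf_\omega$. Let $r_i$ and $d_i$ be the ranks and the values of $\deg_\omega$ on its slope Harder-Narasimhan factors. By the Bogomolov inequality and the Hodge index theorem, the $i$-th factor has $\ch_2^B\leq d_i^2/(2r_iV)$. All $d_i$ have the same sign, so
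\begin{equation}\label{eq:bog}
D(F)\leq\frac{(\deg_\omega F)^2}{2V}-\frac V2\rk F .
\end{equation}

Let $\alpha\neq0$ be a nef class proportional to a rational class. Fix a rational ample class $h$, and choose $c_t>0$ such that
\begin{equation}\label{eq:path}
\omega_t=c_t(h+t\alpha)
\end{equation}
is admissible. Since $h\cdot\alpha>0$, we have $c_t\to0$ as $t\to\infty$.

\begin{lemma}\label{lem:limit}
Let $K$ be a coherent sheaf on $S$.
\begin{enumerate}
\item If all subsheaves of $K$ have $\deg_\alpha\leq0$, then $\rho^0(K)=D(Q)$ for some torsion subsheaf $Q\subset K$, possibly zero.
\item If all nonzero torsion free quotients of $K$ have $\deg_\alpha>0$, then $\rho^2(K)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $C$ be an upper bound for $\deg_h$ on the subsheaves of $K$, and let $K_t$ be the largest subsheaf of $K$ in $\kt_{\omega_t}$. Then $\deg_{\omega_t}K_t\leq c_tC$. The object $Q=\kh^0_\kb(K)=\kh^0_\kb(K_t)$ is a subobject of $K_t$ in $\ka_{\omega_t}$, so it is a sheaf. Let $F$ be the quotient of $Q$ by its torsion subsheaf. This is also a quotient in $\ka_{\omega_t}$. Therefore $F\in\kp_{\omega_t}((\half,1])$ and $0\leq\deg_{\omega_t}F\leq c_tC$. If $F\neq0$, then $D(F)>0$, which contradicts \eqref{eq:bog} for large $t$. So $Q$ is torsion. The kernel of the map of sheaves $Q\to K_t$ lies in $\kf_{\omega_t}$, hence it is zero.

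(2) On these quotients $\deg_h$ is bounded below, and $\deg_\alpha$ is positive with values in a discrete group. Hence $K\in\kt_{\omega_t}$ for large $t$.
\end{proof}

For $P$ ample, the following result is well known; see \cite{AB,AM}.

\begin{proposition}\label{prop:line}
Let $L$ be a line bundle, and suppose that $P=c_1(L)-B$ satisfies $P^2=V$. If $P$ is nef, then $L$ is stable of phase $\half$ for every admissible $\omega$. If $-P$ is nef, the same holds for $L[1]$.
\end{proposition}

\begin{proof}
Suppose that $P$ is nef. Then $D(L)=0$ and $L\in\ka_\omega$ for all admissible $\omega$. If $L$ is not stable, there is a triangle $K\to L\to Q$ of nonzero objects with $K\in\kp(\geq\half)$ and $Q\in\kp(\leq\half)$. By Lemma \ref{lem:indep}, these conditions hold for every admissible $\omega$. Together with $L\in\ka_\omega$, they imply that $K$ and $Q$ lie in $\ka_\omega$. So $K$ is a torsion free sheaf in $\kt_\omega$, with $D(K)\geq0$ and $0<\deg_\omega K\leq\omega\cdot P$.

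Let $\omega$ tend to $P$. Then \eqref{eq:bog} gives $\rk K=1$. Thus $K=I_Z\otimes L(-G)$, with $G$ effective and $Z$ finite. We have $0\leq P\cdot(P-G)\leq V$, while $D(K)\geq0$ reads $(P-G)^2\geq V+2\,{\rm length}(Z)$. The Hodge index theorem forces $G=0$ and $Z=\emptyset$. Then $Q=0$, a contradiction.

If $-P$ is nef, apply the same argument to a triangle $K\to L[1]\to Q$. Now $Q=F[1]$ with $F\in\kf_\omega$, $D(F)\geq0$ and $|\deg_\omega F|\leq|\omega\cdot P|$. Letting $\omega$ tend to $-P$, we find that $F$ has rank one, so $F=I_Z\otimes L(G)$ with $G$ effective. The Hodge index theorem gives $F=L$, so $K=0$.
\end{proof}

\section{Orthogonal objects from Fourier-Mukai transforms}\label{sect:FM}

In this section, we construct test objects as transforms of vector bundles on curves, and we prove the following Theorem.

\begin{theorem}\label{thm:minimal}
\begin{enumerate}
\item On a relatively minimal elliptic surface with a section, every datum is Faltings.
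\item On an abelian surface, $(B,V)$ is a Faltings datum whenever $V=\omega^2$ for a rational ample class $\omega$.
\end{enumerate}
\end{theorem}

\subsection{Reduction to a curve}
Let $Y$ be a smooth projective surface and $\Psi:\Db(Y)\to\Db(S)$ an equivalence such that
\begin{equation}\label{eq:points}
\Psi(k(y))\in\kp(\thalf)\quad\text{for all }y\in Y .
\end{equation}
The linear form $D\circ\Psi$ on the numerical Grothendieck group of $Y$ vanishes on points. So there are $A\in\NS(Y)_\QQ$ and $c\in\QQ$ with
\[ D(\Psi U)=A\cdot c_1(U)+c\rk U .\]

\begin{lemma}\label{lem:amplitude}(Compare \cite[Lemma 10.1]{Br2}.)
For a sheaf $U$ on $Y$, we have $\rho^j(\Psi U)=0$ unless $j\in\{0,1\}$. If $U$ is torsion, then also $\rho^1(\Psi U)=0$. In particular, $A$ is nef.
\end{lemma}

\begin{proof}
Let $W\in\Db(Y)$ be such that $\Psi W$ is semistable of phase $\phi$. If $\phi>\thalf$, then $\Hom(W,k(y)[m])=0$ for all $y$ and all $m\leq0$. So $W$ is concentrated in negative degrees, and $\Hom(W,U)=0$.

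If $\phi<\half$, Serre duality gives $\Hom(W,k(y)[m])=0$ for $m\geq1$. So $W$ is locally a complex of free modules in degrees $\geq0$, and $\Hom(U,W)=0$ for $U$ torsion. If $\phi<-\half$, the same argument puts $W$ in degrees $\geq1$, and $\Hom(U,W)=0$ for every sheaf $U$.

Hence the phases of $\Psi U$ lie in $[-\half,\thalf]$, and in $[\half,\thalf]$ if $U$ is torsion. As $D$ vanishes at the endpoints, the claims on $\rho^j$ follow. Finally, $A\cdot Z=\rho^0(\Psi\ko_Z)\geq0$ for every curve $Z$.
\end{proof}

\begin{proposition}\label{prop:criterion}
Suppose moreover that $A$ is the pull-back of an ample class under a birational morphism $Y\to\overline Y$ to a normal projective surface. Then $(B,V)$ is a Faltings datum.
\end{proposition}

\begin{proof}
Let $T=\Psi W$ be an object of $\kb$, and let $W^j$ be the cohomology sheaves of $W$. Filter each $W^j$ by its torsion subsheaf and by the Harder-Narasimhan filtration of the torsion free quotient for the $A$-slope. Let $U_1,\dots,U_s$ be all the torsion free factors.

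Take $n$ large and divisible, and let $\Gamma\in|nA|$ be general. This is a smooth connected curve, contained in the open set where $Y\to\overline Y$ is an isomorphism. It contains no associated point of the graded pieces, so restriction to $\Gamma$ is exact on our filtrations. Each $U_i|_\Gamma$ is a semistable bundle, by Flenner's restriction theorem on the normal surface $\overline Y$ \cite[Theorem 7.1.1]{HL}.

Let $M$ be a vector bundle on $\Gamma$ of slope $nc+g(\Gamma)-1$, and set $r=n\rk M$. By Riemann-Roch, $\chi(U|_\Gamma\otimes M)=rD(\Psi U)$ for all $U\in\Db(Y)$. We claim that $M$ can be chosen so that each $U_i|_\Gamma\otimes M$ has at most one nonzero cohomology group. By Faltings' theorem, there are bundles $M_i\neq0$ with $H^*(U_i|_\Gamma\otimes M_i)=0$. Taking direct sums, we may assume that they have a common rank $R$ with $Rnc\in\ZZ$. Each $M_i$ contains, or is contained in, a bundle of rank $R$ and of the required slope. This bundle has the desired property with respect to $U_i$. The property is open, and the stack of bundles of fixed rank and degree on $\Gamma$ is irreducible. The claim follows.

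Consider $M$ as a sheaf on $Y$ and put $E=(\Psi(M^\vee))^\vee$. We have
\[ H^*(S,\Psi U\otimes E)=H^*(\Gamma,U|_\Gamma\otimes M) \]
for all $U$. So $\chi(-\otimes E)=rD$. Evaluating on a point, we see that $E$ is a test object of rank $r$.

Let $W^j_+\subset W^j$ be the step of the filtration made of the torsion and of the factors with $D(\Psi U_i)>0$, and let $W^j_-$ be the quotient. By our choice of $M$, we have $H^1(W^j_+|_\Gamma\otimes M)=0$ and $H^0(W^j_-|_\Gamma\otimes M)=0$. Lemmas \ref{lem:compare} and \ref{lem:amplitude} give
\[ \frac1r\,h^j(T\otimes E)=D(\Psi W^j_+)-D(\Psi W^{j-1}_-)\leq\rho^j(T). \]
The right hand side is zero for $j\neq0$, so $E$ computes $T$.
\end{proof}

\subsection{Elliptic surfaces}
We prove part (1) of Theorem \ref{thm:minimal}. Let $S\to C$ be relatively minimal, with section $\sigma$ and fiber class $f$. By Remark \ref{rem:easy}, we may assume that $B$ is ample. Write $B\cdot f=b/a$ with $a,b$ positive and coprime.

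We recall a result of Bridgeland \cite[Theorem 1.2 and Section 4]{Br1}. Fix a polarization of $S$ whose fiber degree is prime to $b$. Consider the moduli space of stable sheaves on the fibers with $c_1=af$ and $\chi=b$. Its component $Y$ containing the stable bundles on the smooth fibers is a relatively minimal elliptic surface over $C$. It has a universal sheaf $\ku$, which defines an equivalence $\Phi:\Db(Y)\to\Db(S)$, and $\Phi$ restricts to an equivalence on each smooth fiber.

We take the polarization $H_N=NB+\sigma$, with $N$ large and divisible. Its fiber degree is congruent to $1$ modulo $b$. Set $\Psi=\Phi[1]$.

\begin{lemma}
The equivalence $\Psi$ satisfies \eqref{eq:points}.
\end{lemma}

\begin{proof}
For a sheaf $Q$ supported on a fiber, $D(Q)=\chi(Q)-B\cdot c_1(Q)$. In particular $D(\ku_y)=0$. For a subsheaf $Q\subset\ku_y$, stability gives
\[ \chi(Q)\leq\frac ba\cdot\frac{H_N\cdot c_1(Q)}{H_N\cdot f}. \]
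There are finitely many possibilities for $c_1(Q)$, independently of $N$, and the right hand side tends to $B\cdot c_1(Q)$ as $N\to\infty$. Since $D$ has discrete values, we get $D(Q)\leq0$ for all $Q$ and $y$ once $N$ is large. Lemma \ref{lem:limit}(1), with $\alpha=f$, shows that $\rho^0(\ku_y)=0$. So the object $\ku_y$ of $\ka_\omega$ has no factor of phase greater than $\half$. As $D(\ku_y)=0$, it lies in $\kp(\half)$.
\end{proof}

\begin{lemma}
The class $A$ satisfies the hypothesis of Proposition \ref{prop:criterion}.
\end{lemma}

\begin{proof}
We also write $f$ for the fiber class of $Y$. Let $Z\subset Y$ be an integral curve dominating $C$, let $Z'$ be its normalization, and put $G=\Phi(\ko_{Z'})$. The pull-back of $\ku$ to $S\times Z'$ is flat over $Z'$ with pure fibers, so it is pure of dimension two. Its support is finite over $S$. Hence $G$ is a torsion free sheaf of rank $a\,Z\cdot f$. On a general fiber, it is a direct sum of stable bundles of slope $b/a$. So $\deg_fG=0$, and all subsheaves of $G$ have $\deg_f\leq0$.

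Take $\alpha=f$ in \eqref{eq:path}, and let $G_t$ be the largest subsheaf of $G$ in $\kt_{\omega_t}$. Both $\deg_{\omega_t}G_t$ and $\deg_{\omega_t}(G/G_t)$ tend to zero. Applying \eqref{eq:bog} to these two sheaves, we get in the limit
\[ A\cdot Z=-D(G)\geq\frac{aV}2\,Z\cdot f .\]
Since $A$ is nef, it follows that $A-\frac{aV}2f$ is nef.

Next, $A\cdot f\neq0$. Otherwise $D\circ\Psi$ would vanish on all sheaves on a smooth fiber of $Y$. Then $D$ would vanish on all sheaves on the corresponding fiber of $S$, whereas $D(k(x))=1$. We conclude that $A^2\geq\frac{aV}2A\cdot f>0$, and that each integral curve orthogonal to $A$ is a component of a reducible fiber. These curves form a negative definite configuration of $(-2)$-curves. They can be contracted to rational double points of a projective surface $\overline Y$ \cite{Ar}. The class $A$ descends to $\overline Y$, where it is ample by the Nakai criterion.
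\end{proof}

Part (1) of Theorem \ref{thm:minimal} now follows from Proposition \ref{prop:criterion}.

\subsection{Abelian surfaces}
We prove part (2). Suppose first that $B+\omega=c_1(L)$ for a line bundle $L$. Let $Y$ be the dual abelian surface and $\Phi:\Db(Y)\to\Db(S)$ Mukai's equivalence \cite{Mu}. Set $\Psi=L\otimes\Phi(-)[1]$. Condition \eqref{eq:points} holds by Proposition \ref{prop:line}.

The functor $\Phi$ sends a Chern character $(0,Z,e)$ to $(e,-\widehat Z,0)$, where $Z\mapsto\widehat Z$ is an isometry $\NS(Y)\to\NS(S)$ identifying the ample cones. Since $V=\omega^2$, we find $A\cdot Z=\omega\cdot\widehat Z$. So $A$ is ample and Proposition \ref{prop:criterion} applies.

In general, let $\mu:S\to S$ be the multiplication by an integer $n>0$ such that $\mu^*(B+\omega)$ is integral. We have just seen that $(\mu^*B,n^4V)$ is a Faltings datum. Compare the stability conditions given by $(\mu^*B,\mu^*\omega)$ and by $(B,\omega)$. Since $\mu$ is \'etale, $\mu^*$ and $\mu_*$ preserve slope semistability, hence the tilted hearts, and $\mu_*$ preserves the central charge. The object $\mu_*\mu^*T$ is a direct sum of twists of $T$ by numerically trivial line bundles. It follows that if $T$ is semistable, then $\mu^*T$ is semistable of the same phase. So $\mu^*$ preserves the hearts $\kb$. If $E$ is a test object computing $\mu^*T$, the projection formula shows that $\mu_*E$ is a test object computing $T$. This completes the proof of Theorem \ref{thm:minimal}.

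\section{Orthogonal objects and birational transformations}\label{sect:blowup}

Let $S$ be any smooth projective surface, and let $p:\wt S\to S$ be the blow-up of a point $x$, with exceptional curve $\Theta$. In this section, we lift test objects from $S$ to $\wt S$.

\begin{theorem}\label{thm:blowup}
Let $(B,V)$ be a Faltings datum on $S$. Let $\beta$ be a rational number with $|\beta|\leq\half$ and $\beta^2<V$. Then $(p^*B+\beta\Theta,\,V-\beta^2)$ is a Faltings datum on $\wt S$.
\end{theorem}

We first note two consequences. Induction and Remark \ref{rem:easy}(3) give the following.

\begin{corollary}\label{cor:birational}
Let $p:S\to S_0$ be a composition of blow-ups, and let $\Theta_i$ be the total transforms of the exceptional curves. Given a datum $(B,V)$ on $S$, write
\[ B=p^*B_0+\sum(k_i+\beta_i)\Theta_i,\qquad k_i\in\ZZ,\quad|\beta_i|\leq\half .\]
If $(B_0,V+\sum\beta_i^2)$ is a Faltings datum on $S_0$, then $(B,V)$ is a Faltings datum on $S$.
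\end{corollary}

Combining this with Theorem \ref{thm:minimal}(1), we obtain the orthogonality theorem.

\begin{corollary}\label{cor:elliptic}
Let $S$ be a smooth projective surface with an elliptic fibration which has a section. The fibration need not be relatively minimal. For every datum $(B,V)$ and every $T\in\Db(S)$, there is a test object $E$ computing $T$. In particular, $h^j(T\otimes E)=\rk(E)\rho^j(T)$ for all $j$, and $H^*(T\otimes E)=0$ if $T$ is semistable of phase $\half$.
\end{corollary}

The rest of this section proves Theorem \ref{thm:blowup}. We mark with a tilde everything attached to the datum on $\wt S$, and we put $\lambda=\half+\beta\in[0,1]$. A direct calculation gives
\begin{equation}\label{eq:Dtilde}
\wt D(p^*T)=D(T),\qquad \wt D(Q)=\chi(Q)-(1-\lambda)m,
\end{equation}
where $T\in\Db(S)$ and $Q$ is a sheaf supported on $\Theta$ with $c_1(Q)=m\Theta$.

\subsection{From $S$ to $\wt S$}

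\begin{lemma}\label{lem:pullback}
\begin{enumerate}
\item We have $\wt\rho^{\,0}(\ko_\Theta)=\lambda$ and $\wt\rho^{\,1}(\ko_\Theta(-1))=1-\lambda$. All other $\wt\rho^{\,j}$ of these two sheaves vanish.
\item We have $\rho^j(T)\leq\wt\rho^{\,j}(p^*T)$ for all $T\in\Db(S)$ and all $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix an admissible class $\omega$ on $S$ proportional to a rational class. We apply Lemma \ref{lem:limit} on $\wt S$ with $\alpha=p^*\omega$.

(1) The nonzero subsheaves of $\ko_\Theta$ are the sheaves $\ko_\Theta(-i)$ with $i\geq0$, and they have $\wt D=\lambda-i$. So $\wt\rho^{\,0}(\ko_\Theta)\leq\lambda$ and $\wt\rho^{\,0}(\ko_\Theta(-1))=0$. We conclude because $\wt D=\wt\rho^{\,0}-\wt\rho^{\,1}$ on torsion sheaves.

(2) We claim that $\wt\rho^{\,j}(p^*U)=0$ for $U\in\ka_\omega$ and $j\neq0,1$. Observe that, by \eqref{eq:Dtilde}, a sheaf $Q$ supported on $\Theta$ with $H^0(Q)=0$ has $\wt D(Q)\leq0$.

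Let $U\in\kt_\omega$. The complex $p^*U$ has two cohomology sheaves, $L_0$ in degree $0$ and $L_1$ in degree $-1$. Nonzero torsion free quotients of $L_0$ have $\deg_\alpha>0$, so $\wt\rho^{\,2}(L_0)=0$. The sheaf $L_1$ is supported on $\Theta$, and it has no sections because $p_*p^*U=U$. So $\wt\rho^{\,0}(L_1)=0$. This proves the claim for $U$.

Let $F\in\kf_\omega$. It has homological dimension at most one, so $p^*F$ is a sheaf. All subsheaves of $p^*F$ have $\deg_\alpha\leq0$. Its torsion is supported on $\Theta$, and has no sections because $p_*p^*F=F$ is torsion free. So $\wt\rho^{\,0}(p^*F)=0$, which proves the claim for $F[1]$, and hence for all of $\ka_\omega$.

Let now $U^j\in\ka_\omega$ be the cohomology objects of $T$. By \eqref{eq:plus} and Lemma \ref{lem:compare} for the identity functor, $\rho^j(T)=D(U^j_+)-D(U^{j-1}/U^{j-1}_+)$. By Lemma \ref{lem:compare} for $p^*$, this is at most $\wt\rho^{\,j}(p^*T)$.
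\end{proof}

\subsection{Elementary modifications}
By Orlov's theorem \cite{Or}, there is a semiorthogonal decomposition $\Db(\wt S)=\langle p^*\Db(S),\ko_\Theta\rangle$. So every object of $\Db(\wt S)$ has the form
\begin{equation}\label{eq:sod}
\wt T=\fib(p^*T\to v\otimes\ko_\Theta),
\end{equation}
where $T\in\Db(S)$ and $v=\bigoplus v^j[-j]$ is a finite dimensional graded vector space. By adjunction, the morphism corresponds to a morphism $T\to v\otimes k(x)$.

Let $E$ be a test object on $S$ of rank $r$ which is a vector bundle near $x$, with fiber $E_x$. We get linear maps
\[ \varphi^j_E:H^j(T\otimes E)\longrightarrow v^j\otimes E_x .\]
Suppose that $\lambda r$ is an integer. A surjection $q:E_x\to\CC^{\lambda r}$ defines the elementary modification
\[ \wt E=\fib\bigl(p^*E(\Theta)\to\CC^{\lambda r}\otimes\ko_\Theta(-1)\bigr). \]
Near $\Theta$, it is isomorphic to $\ko^{\lambda r}\oplus\ko(\Theta)^{(1-\lambda)r}$. We have $p_*\wt E=E$ and $H^*(\wt E|_\Theta)=\CC^{\lambda r}$ in degree zero, and the restriction map between them is given by $q$. Comparing with \eqref{eq:Dtilde}, we see that $\wt E$ is a test object on $\wt S$. Moreover, \eqref{eq:sod} yields a long exact sequence
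\begin{equation}\label{eq:les}
\cdots\to H^j(\wt T\otimes\wt E)\to H^j(T\otimes E)\xrightarrow{(1\otimes q)\varphi_E^j}v^j\otimes\CC^{\lambda r}\to\cdots
\end{equation}

\subsection{The choice of the test object}
Fix an object $\wt T$ of $\wt\kb$, written as in \eqref{eq:sod}. For a subspace $w\subset v^j$, put $T_w=\fib(T\to(v^j/w)\otimes k(x)[-j])$. Then $H^j(T_w\otimes E)$ is the preimage of $w\otimes E_x$ under $\varphi^j_E$. We compare the two functions
\[ F^j_E(w)=\frac1r\,h^j(T_w\otimes E)-\lambda\dim w,\qquad F^j(w)=\rho^j(T_w)-\lambda\dim w .\]
The first is upper semicontinuous on each Grassmannian, and it is supermodular in the sense of the Appendix. The two agree at $w$ if $E$ computes $T_w$. Since any finite set of objects is computed by some $E$, the function $F^j$ is supermodular too. It takes finitely many values, because $0\leq\rho^j(T_w)\leq\rho^j(T)$.

Let $m_j$ be the maximum of $F^j$, attained at a subspace $w^j$. Put $w^\bullet=\bigoplus w^j[-j]$ and
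\[ T'=\fib\bigl(T\to(v/w^\bullet)\otimes k(x)\bigr). \]
A given test object need not compute all the $T_w$, since there are infinitely many of them. The following weaker statement is enough.

\begin{lemma}\label{lem:choice}
There is a test object $E$ computing $k(x)$, $T$, $T'$ and all the $T_{w^j}$, such that $\max F^j_E=m_j$ for all $j$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:super} to each $F^j$ with $v^j\neq0$. We get finite sets $\kw^j$ of subspaces and a common $\delta>0$. All test objects in this proof are chosen to compute the objects in the statement and the $T_w$ with $w\in\kw^j$.

Let $G$ be the disjoint union of the Grassmannians of all nonzero $v^j$, and let $g=\dim G$. Call $E$ \emph{bad} at a point $w\subset v^j$ of $G$ if $F^j_E(w)>F^j(w)$. Let $Z\subset G$ be closed and irreducible, and let $w_0$ minimize $F^j$ on $Z$. If $E$ computes $T_{w_0}$, then by semicontinuity $E$ is not bad on a neighborhood of $w_0$ in $Z$. Hence, given finitely many closed subsets of $G$, one can find $E$ which is not bad on a dense open part of each of them.

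We choose $E_1,E_2,\dots$ one after the other. At each stage we keep closed sets $G=Z_0\supset Z_1\supset\cdots$ with $\dim Z_k\leq g-k$, such that at a point outside $Z_k$ fewer than $k$ of the objects chosen so far are bad. At the start, $Z_k=\emptyset$ for $k\geq1$. The next object is chosen not to be bad on dense open subsets $U_k\subset Z_k$. Then each $Z_{k+1}$ is replaced by $Z_{k+1}\cup(Z_k\setminus U_k)$, which preserves our conditions. Since $Z_{g+1}$ is always empty, at most $g$ of the $E_i$ are bad at any given point of $G$.

Replacing $E_1,\dots,E_n$ by direct sums of copies of themselves, we may assume that they have the same rank. Let $E$ be their direct sum. Then $F^j_E$ is the average of the $F^j_{E_i}$. We always have $F^j_{E_i}\leq F^j+\rho^j(T)$, since $H^j(T_w\otimes E_i)\subset H^j(T\otimes E_i)$. Therefore
\[ F^j_E\leq F^j+\frac gn\rho^j(T)<F^j+\delta \]
for large $n$. As $F^j_E=F^j$ on $\kw^j$, Lemma \ref{lem:super} gives $\max F^j_E=m_j$. For $v^j=0$ this equality holds because $E$ computes $T$.
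\end{proof}

\subsection{Proof of Theorem \ref{thm:blowup}}
Take $E$ as in Lemma \ref{lem:choice}. Replace it by a direct sum of copies of itself, of sufficiently divisible rank $r$, and let $q$ be general. By Lemma \ref{lem:ncrank}, the kernel of $(1\otimes q)\varphi^j_E$ has dimension $rm_j$ for every $j$. Then \eqref{eq:les} and \eqref{eq:computes} give
\[ \frac1r\,h^j(\wt T\otimes\wt E)=m_j+m_{j-1}+\lambda\dim v^{j-1}-\rho^{j-1}(T). \]
Write $a_j=\dim w^j$ and $b_j=\dim v^j/w^j$. The kernel of $H^j(T\otimes E)\to(v^j/w^j)\otimes E_x$ has dimension $r(m_j+\lambda a_j)$. So the long exact sequence for $T'$ gives
\[ \rho^j(T')=(m_j+\lambda a_j)+(m_{j-1}+\lambda a_{j-1})+b_{j-1}-\rho^{j-1}(T). \]
Subtracting, we obtain
\begin{equation}\label{eq:count}
\frac1r\,h^j(\wt T\otimes\wt E)=\rho^j(T')-\lambda a_j-(1-\lambda)b_{j-1}.
\end{equation}

Now let $T''=\fib(p^*T\to(v/w^\bullet)\otimes\ko_\Theta)$. Since $\fib(p^*k(x)\to\ko_\Theta)=\ko_\Theta(-1)[1]$, the octahedral axiom provides two triangles
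\[ p^*T'\to T''\to(v/w^\bullet)\otimes\ko_\Theta(-1)[1],\qquad \wt T\to T''\to w^\bullet\otimes\ko_\Theta .\]
Using Lemma \ref{lem:pullback}, we deduce
\begin{align*}
\rho^j(T')\leq\wt\rho^{\,j}(p^*T')&\leq\wt\rho^{\,j}(T'')+(1-\lambda)b_{j-1}\\
&\leq\wt\rho^{\,j}(\wt T)+\lambda a_j+(1-\lambda)b_{j-1}.
\end{align*}
Together with \eqref{eq:count}, this gives $h^j(\wt T\otimes\wt E)\leq r\wt\rho^{\,j}(\wt T)$, which is zero for $j\neq0$. So $\wt E$ computes $\wt T$, and Theorem \ref{thm:blowup} is proved.

\section{Existence of Ulrich sheaves}\label{sect:ulrich}

We now apply the previous results to a pair of line bundles on a cover of the given surface.

\begin{theorem}\label{thm:ulrich}
Let $X\subset\PP^N$ be an integral projective surface, and suppose that a resolution of $X$ is not of general type. Then $X$ carries an Ulrich sheaf. In particular, if $X$ is smooth, it carries an Ulrich bundle.
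\end{theorem}

The module of twisted global sections of an Ulrich sheaf is free over a linear Noether normalization, with generators in degree zero. So we get the following.

\begin{corollary}
For $X$ as above, the homogeneous coordinate ring of $X$ has a nonzero finitely generated graded maximal Cohen-Macaulay module, whose resolution over $\CC[x_0,\dots,x_N]$ is linear.
\end{corollary}

The proof of Theorem \ref{thm:ulrich} rests on two lemmas.

\begin{lemma}\label{lem:cover}
There is a generically finite surjective morphism $\gamma:S\to X$ from a smooth projective surface $S$ which either has an elliptic fibration with a section, or is birational to an abelian surface.
\end{lemma}

\begin{proof}
We use the classification of surfaces. A birationally ruled surface is dominated by the product of a curve and an elliptic curve. Enriques surfaces, bielliptic surfaces and surfaces of Kodaira dimension one are elliptic. A projective K3 surface is swept out by a family of curves of geometric genus one (see \cite[Appendix]{MM} and \cite[Chapter 13]{Hu}), so it is dominated by an elliptic surface. Thus, unless $X$ is birational to an abelian surface, it is dominated by an elliptic surface. After a base change the fibration has a section. It remains to resolve the singularities and the indeterminacy of the map to $X$.
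\end{proof}

\begin{lemma}\label{lem:pair}
Let $S$ be as in Lemma \ref{lem:cover}, and let $H$ be a nef and big divisor on $S$. There is an object $E\in\Db(S)$ of positive rank with $H^*(E)=H^*(E(H))=0$.
\end{lemma}

\begin{proof}
It suffices to find a Faltings datum for which $\ko[1]$ and $\ko(H)$ lie in $\kp(\half)$. By Proposition \ref{prop:line}, they are stable of phase $\half$ for the datum $(H/2,H^2/4)$. If $S$ is elliptic with a section, we conclude by Corollary \ref{cor:elliptic}.

Otherwise, let $p:S\to S_0$ be the morphism to the abelian minimal model. Write $H=p^*H_0-\sum m_i\Theta_i$. Here $H_0$ is ample and the $m_i$ are nonnegative integers. If they all vanish, we apply Corollary \ref{cor:birational} and Theorem \ref{thm:minimal}(2) with $\omega=H_0/2$.

If not, we perturb the datum to meet the hypothesis on the volume. Put $c=H_0^2/H^2>1$ and $\xi=p^*H_0-cH$, so that $\xi\cdot H=0$. For small rational $t>0$, consider
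\[ B_t=\frac H2+t\xi,\qquad V_t=\frac{H^2}4+t^2\xi^2 .\]
For this datum we still have $D(\ko)=D(\ko(H))=0$. Stability of a given object is an open condition on the space of stability conditions \cite[Proposition 3.3]{BM}. So $\ko[1]$ and $\ko(H)$ remain stable, and their phase remains $\half$.

Let $\beta_i\in\{0,-\half\}$ be congruent to $-m_i/2$ modulo $\ZZ$. The coefficient of $\Theta_i$ in $B_t$ is congruent to $\beta_i+tcm_i$, which lies in $[-\half,\half]$ for small $t>0$. The volume on $S_0$ in Corollary \ref{cor:birational} is therefore
\[ V_t+\sum(\beta_i+tcm_i)^2=(c-1)^2H_0^2\,P(t), \]
where $P$ is a monic quadratic polynomial with rational coefficients, and $P(0)>0$. Write $P(t)=(t+t_0)^2+e$. The rational points of the conic $(s-t-t_0)(s+t+t_0)=e$ are dense in its real points. Hence there are arbitrarily small rational $t>0$ with $P(t)=s^2$ for some $s\in\QQ_{>0}$. For such $t$, Theorem \ref{thm:minimal}(2) applies with $\omega=(c-1)sH_0$. By Corollary \ref{cor:birational}, $(B_t,V_t)$ is a Faltings datum.
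\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ulrich}]
Take $\gamma:S\to X$ as in Lemma \ref{lem:cover}, let $\ko(H)=\gamma^*\ko_X(1)$, and take $E$ as in Lemma \ref{lem:pair}. The complex $U=(\gamma_*E)(2)$ has positive rank, and $U(-1)$ and $U(-2)$ have no cohomology.

Let $\nu:X\to\PP^2$ be a finite linear projection. Then $\nu_*U$ is right orthogonal to $\ko(1)$ and $\ko(2)$. Since $\ko,\ko(1),\ko(2)$ is a full exceptional collection on $\PP^2$, the complex $\nu_*U$ is a direct sum of shifts of $\ko$. As $\nu$ is finite, each cohomology sheaf of $U$ has trivial direct image. At least one of them is nonzero, and it is an Ulrich sheaf. It has depth two at every closed point, so it is locally free if $X$ is smooth.
\end{proof}

\begin{remark}
For surfaces of general type there is a numerical obstruction. An Ulrich bundle $U$ of rank $r$ on a smooth surface $X$ with hyperplane class $H$ is slope semistable. For $B=(3H+K_X)/2$, Riemann-Roch gives $H\cdot\ch_1^B(U)=0$ and $\ch_2^B(U)=\frac r8(K_X^2-8\chi(\ko_X)-H^2)$. The Bogomolov inequality then requires $H^2\geq K_X^2-8\chi(\ko_X)$. For the surfaces of Theorem \ref{thm:ulrich}, the right hand side is at most one.
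\end{remark}

\appendix
\section{Supermodular functions and general quotients}

This Appendix contains the linear algebra used in Section \ref{sect:blowup}. Let $v$ be a finite dimensional vector space. A real function $F$ on the set of subspaces of $v$ is \emph{supermodular} if
\[ F(a)+F(b)\leq F(a\cap b)+F(a+b) \]
for all $a,b$. Let $\varphi:u\to v\otimes e$ be a linear map of finite dimensional spaces, with $r=\dim e>0$, and let $\lambda\in[0,1]$ be rational. Then
\[ F_\varphi(w)=\frac1r\dim\varphi^{-1}(w\otimes e)-\lambda\dim w \]
is supermodular. It does not change when $\varphi$ is replaced by $\varphi^{\oplus l}:u^{\oplus l}\to v\otimes e^{\oplus l}$.

\begin{lemma}\label{lem:ncrank}
Let $l$ be sufficiently divisible, and let $q:e^{\oplus l}\to\CC^{\lambda rl}$ be a general surjection. Then the kernel of $(1\otimes q)\varphi^{\oplus l}$ has dimension $rl\max F_\varphi$.
\end{lemma}

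\begin{proof}
We use the formula for the noncommutative rank of a space of matrices; see \cite{FR} and \cite[Theorem 1.5]{IQS}. For a linear subspace $\mathcal X\subset\Hom(u,u')$ and $l$ sufficiently divisible, it says that a general element of $\mathcal X\otimes{\rm Mat}_l(\CC)$ has a kernel of dimension
\[ l\,\max_{u_1\subset u}\,(\dim u_1-\dim\mathcal Xu_1). \]

The case $\lambda=0$ is clear. Otherwise we may assume that $k=\lambda r$ is a positive integer. Take $u'=v\otimes\CC^k$, and let $\mathcal X$ be the space of the maps $(1\otimes q_0)\varphi$ with $q_0\in\Hom(e,\CC^k)$. The elements of $\mathcal X\otimes{\rm Mat}_l(\CC)$ are the maps $(1\otimes q)\varphi^{\oplus l}$, and a general $q$ is surjective. For $u_1\subset u$, we have $\mathcal Xu_1=w\otimes\CC^k$, where $w$ is the smallest subspace with $\varphi(u_1)\subset w\otimes e$. So the maximum above equals $r\max F_\varphi$.
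\end{proof}

\begin{lemma}\label{lem:super}
Let $F$ be a supermodular function with finitely many values and with maximum $m$. There are $\delta>0$ and a finite set $\kw$ of subspaces with the following property. If $F'$ is supermodular, $F'<F+\delta$ everywhere, and $F'=F$ on $\kw$, then $\max F'=m$.
\end{lemma}

\begin{proof}
Call $w$ \emph{optimal} if $F(w)=m$. Optimal subspaces are closed under sums and intersections. Let $\kw$ be a maximal chain $w_0\subset\dots\subset w_k$ of optimal subspaces. Then $w_0$ is the smallest optimal subspace and $w_k$ is the largest. Choose $\delta$ such that $F\leq m-\delta$ on all subspaces which are not optimal. On these we have $F'<m$, while $F'=m$ on $\kw$.

Let $w$ be optimal. The subspace $(w\cap w_i)+w_{i-1}$ is optimal and lies between $w_{i-1}$ and $w_i$, so it equals one of them. Supermodularity of $F'$, applied to $w\cap w_i$ and $w_{i-1}$, gives $F'(w\cap w_i)\leq F'(w\cap w_{i-1})$. Hence $F'(w)\leq F'(w_0)=m$.
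\end{proof}

\end{document}
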